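\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbf{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cj}{\mathcal{C}}
\newcommand{\dm}{\,\mathrm{d}\mu}
\newcommand{\Lip}{\operatorname{Lip}}

\title{\large\textbf{MULTIPLE MIXING FOR MEASURE PRESERVING\\ ACTIONS OF ADELE GROUPS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a simply connected, absolutely almost simple group over a global field. We prove that every probability preserving action of the adele group $\G(\A)$ with a uniform spectral gap is mixing of all orders, with a power saving in the height. For automorphic quotients this removes the isotropy assumption from a theorem of Bj\"orklund, Einsiedler and Gorodnik and gives analogues over function fields. In higher rank and characteristic different from two, it shows that every mixing action of $\G(\A)$ is mixing of all orders.
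\end{abstract}

\section{Introduction}

\noindent\textbf{Background.} Let a locally compact group $G$ act measurably on a standard probability space $(\Omega,\mu)$, preserving $\mu$, and write $gf(\omega):=f(g^{-1}\omega)$. The action is \emph{mixing of order $k$} if
\[
\int\prod_{i=1}^k g_if_i\dm\longrightarrow\prod_{i=1}^k\int f_i\dm
\]
for all $f_1,\dots,f_k\in L^\infty(\mu)$ as the elements $g_i^{-1}g_j$, $i\ne j$, leave every compact set. Mixing of order two can be read off from the unitary representation on $L^2(\mu)$. Rokhlin's problem asks whether it implies mixing of all orders. The answer is negative for $\Z^2$ by an example of Ledrappier \cite{Le}, and positive for connected semisimple Lie groups with finite centre by a theorem of Mozes \cite{Mo}. Bj\"orklund, Einsiedler and Gorodnik \cite{BEG} proved a quantitative version of Mozes' theorem. It covers finite products of real and $p$-adic groups, with constants that depend on the primes involved.

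For the adele group $\G(\A)$ of a simple group $\G$ over a global field $F$ this dependence is a serious obstacle, since a sequence may diverge by making one short step at each of larger and larger primes. The known results concern the automorphic quotient $\G(F)\backslash\G(\A)$ over a number field, and they rely on the theory of unipotent flows. Gorodnik, Takloo-Bighash and Tschinkel \cite{GTT} proved mixing of all orders on this space without a rate. A power saving was obtained in \cite[Theorem 1.6]{BEG} by means of the effective equidistribution theorem of \cite{EMV}. There $\G$ must be isotropic at an Archimedean place, and the test functions must be invariant under the compact Archimedean factors. The authors expect the isotropy assumption to be unnecessary and leave its removal open. A related development is the effective equidistribution of semisimple adelic periods, see \cite{EMMV} for maximal subgroups and \cite{ELMW} for compact quotients. The latter offers another approach to the anisotropic case over number fields.

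All of these methods concern homogeneous spaces in characteristic zero. We know of no earlier result for general actions of $\G(\A)$, even without a rate, and of no rate of multiple mixing over function fields.

\bigskip
\noindent\textbf{Main results.} We show that no homogeneous structure is needed: uniform decay of pair correlations alone implies decay of all correlations.

Let $F$ be a global field and let $\G\subseteq\mathrm{SL}_n$ be a connected, simply connected, absolutely almost simple $F$-group. For a place $v$ put $G_v:=\G(F_v)$. If $v$ is finite, let $\mathcal O_v$ be the valuation ring and $q_v$ the order of the residue field, and let a uniformizer have absolute value $q_v^{-1}$. Let $|\cdot|_v$ denote the maximum norm on matrices at finite places and the Euclidean operator norm at Archimedean places. Given a set $\Sigma$ of places, let $G_\Sigma$ be the restricted product of the groups $G_v$, $v\in\Sigma$. We define the \emph{height} on $G_\Sigma$ by
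\[
H(g):=\prod_{v\in\Sigma}\|g_v\|_v,\qquad \|g_v\|_v:=\max\{|g_v|_v,|g_v^{-1}|_v\}.
\]
For finite $v$ and $m\ge0$ put $K_v(m):=\{g\in G_v:|g-1|_v\le q_v^{-m}\}$ and $K_v:=K_v(0)$.

Suppose that $G_\Sigma$ acts on $(\Omega,\mu)$. For Archimedean $v$ let $\Lip_v(f)$ be the least $L$ such that $\|gf-f\|_\infty\le L|g-1|_v$ for all $g\in G_v$. Call $f$ \emph{$1$-bounded} if $\|f\|_\infty\le1$. A $1$-bounded function has \emph{complexity at most $R\ge1$} if $\Lip_v(f)\le R$ for all Archimedean $v\in\Sigma$, and if $f$ is invariant under a product $\prod_v K_v(m_v)$ over the finite places of $\Sigma$ with $\prod_vq_v^{m_v}\le R$.

Let $L^2_0$ be the space of square integrable functions of mean zero. We say that the action has a \emph{uniform spectral gap} with constants $c\ge1$ and $\eta>0$ if the following holds for all $v\in\Sigma$, $g\in G_v$ and $f,f'\in L^2_0$.
\begin{itemize}
\item[(S1)] If $v$ is finite and $f,f'$ are $K_v(m)$-invariant, then
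$|\langle gf,f'\rangle|\le c\,q_v^{cm}\|g\|_v^{-\eta}\|f\|_2\|f'\|_2$.
\item[(S2)] If $v$ is Archimedean, $R\ge1$, and $f,f'$ are $1$-bounded with $\Lip_v(f),\Lip_v(f')\le R$, then
$|\langle gf,f'\rangle|\le cR^c\|g\|_v^{-\eta}$.
\end{itemize}

\begin{theorem}\label{main1}
For every $k\ge1$ there are $C,\delta>0$, depending only on $\G\subseteq \mathrm{SL}_n$, $k$, $c$ and $\eta$, with the following property. Let $\Sigma$ be any set of places, and let $G_\Sigma$ act on $(\Omega,\mu)$ with a uniform spectral gap with constants $c,\eta$. If $f_1,\dots,f_k$ have complexity at most $R$ and $g_1,\dots,g_k\in G_\Sigma$ satisfy $H(g_i^{-1}g_j)\ge M\ge1$ for $i\ne j$, then
\begin{equation}\label{eq:main}
\bigg|\int\prod_{i=1}^kg_if_i\dm-\prod_{i=1}^k\int f_i\dm\bigg|\le CRM^{-\delta}.
\end{equation}
\end{theorem}

The uniformity in $\Sigma$ matters already for a single finite place $v$. There the theorem gives an error of at most $Cq_v^{-\delta}$ for \emph{any} $k$ distinct cosets $g_iK_v$ and \emph{any} $1$-bounded $K_v$-invariant functions. No regularity at other places is required. When $\Sigma$ consists of all places, known spectral estimates lead to the following unconditional statements.

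\begin{theorem}\label{main2}
The estimate \eqref{eq:main} holds for the action of $\G(\A)$ on $\G(F)\backslash\G(\A)$ in each of the following cases:
\begin{itemize}
\item[(i)] $F$ is a number field;
\item[(ii)] $F$ is a function field of odd characteristic and $\G$ has $F$-rank at least two;
\item[(iii)] $F$ is any function field and $\G=\mathrm{SL}_2$.
\end{itemize}
\end{theorem}

Every smooth compactly supported function is a multiple of a function of finite complexity. Thus (i) removes both Archimedean restrictions from \cite[Theorem 1.6]{BEG}. Parts (ii) and (iii) cover all split groups in odd characteristic. Our last result answers Rokhlin's problem for adele groups of higher rank.

\begin{theorem}\label{main3}
Assume that $\operatorname{char}F\ne2$ and that $\G$ has $F$-rank at least two. Then every mixing action of $\G(\A)$ is mixing of all orders. It satisfies \eqref{eq:main} with constants that do not depend on the action.
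\end{theorem}

\medskip
\noindent\textbf{Method of proof.} We repeatedly average a correlation over an amenable subgroup, where the Cauchy--Schwarz inequality is effective, and then use the freedom to conjugate that subgroup.

If the height is carried by small primes, we average over part of a horospherical subgroup. This is the argument of Marcus \cite{Ma}, Mozes \cite{Mo} and \cite{BEG}, run at many places at once. It needs an intermediate scale between the complexity of the functions and the height. For a configuration of bounded diameter in the building at a large prime there is no such scale, and most of the paper is about this case.

Here we average over an abelian quotient of a Moy--Prasad group based at a centre of the configuration. This bounds the correlation by correlations with more points but strictly smaller radius. After boundedly many steps the points lie in a flag variety over the residue field. There we average over translations and dilations of an open cell, in the spirit of Tao's passage to a Borel subgroup in \cite{Ta}. A concatenation argument, of the kind developed in \cite{TZ,PP,Ku,KKL}, reduces the problem to Gowers norms on a projective line, averaged over the choice of the point at infinity. These are estimated by the degree lowering method of Peluse \cite{Pe} and Peluse--Prendiville \cite{PP}. The resulting exponents are very small, and we do not track them.

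\bigskip
\noindent\textbf{Organization of the paper.} Section 2 collects facts on spectral gaps and box norms and deduces Theorems \ref{main2} and \ref{main3} from Theorem \ref{main1}. Section 3 contains two auxiliary estimates over finite fields. Bounded configurations in buildings are treated in Section 4, and Theorem \ref{main1} is proved in Section 5.

\section{Preliminaries}

The symbol $\E$ denotes an expectation or a uniform average. Implied constants in $\ll$ and $O(\cdot)$ may depend on $\G,c,\eta$ and on parameters such as the number of functions. They never depend on the place, on the finite field, on $\Sigma$ or on the functions. In Sections 3 and 4 the letter $\delta$ denotes a positive constant of the same kind, which may decrease from line to line.

\medskip
\noindent\textbf{Good places.} Call a finite place $v$ \emph{good} if the schematic closure of $\G$ in $\mathrm{SL}_n$ over $\mathcal O_v$ is a semisimple group scheme. All but finitely many places are good. At a good place $K_v$ is hyperspecial, and $\G$ is quasi-split and splits over an unramified extension \cite[\S\S3.8--3.9]{Ti}. In particular only finitely many $G_v$ are compact. They contribute a bounded factor to $H$, and at these places (S1) and (S2) are automatic for large $c$. Note also that $\|g\|_v\ge q_v$ for finite $v$ and $g\in G_v\setminus K_v$.

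\medskip
\noindent\textbf{Spectral gaps.} Decay of matrix coefficients is usually stated in the following form. There are maximal compact subgroups $K_v'\subseteq G_v$, equal to $K_v$ for almost all $v$, and constants $c',\eta'>0$ independent of $v$, such that
\begin{equation}\label{eq:kfinite}
|\langle gf,f'\rangle|\le c'\big(\dim\langle K_v'f\rangle\dim\langle K_v'f'\rangle\big)^{c'}\|g\|_v^{-\eta'}\|f\|_2\|f'\|_2
\end{equation}
for all $g\in G_v$ and all $K'_v$-finite $f,f'\in L_0^2$.

This implies a uniform spectral gap. Indeed, (S1) follows from $[K_v':K_v'\cap K_v(m)]\ll q_v^{n^2m}$. At an Archimedean place, summation over $K_v'$-types gives the corresponding bound for smooth vectors in terms of Sobolev norms \cite{KS}. Convolution with a bump function of width $\tau$ changes a function as in (S2) by $O(R\tau)$ and produces a vector with Sobolev norm $O(\tau^{-O(1)})$. Taking for $\tau$ a small negative power of $\|g\|_v$ gives (S2).

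The estimate \eqref{eq:kfinite} is known in the following situations.
\begin{itemize}
\item[(a)] The space is $\G(F)\backslash\G(\A)$ and $F$ is a number field. This is the uniform form of property $(\tau)$, whose proof was completed by Clozel \cite{Cl}; see \cite[\S3]{GMO} and \cite[\S4]{EMMV}.
\item[(b)] We have $\operatorname{char}F\neq2$, the $F$-rank of $\G$ is at least two, and every $G_v$ acts ergodically. This follows from Oh's bound \cite{Oh}, and the constants do not depend on the action.
\item[(c)] The space is $\mathrm{SL}_2(F)\backslash\mathrm{SL}_2(\A)$ and $F$ is a function field. Here $L_0^2$ is tempered at every place by Drinfeld's theorem \cite{Dr} and the description of the non-cuspidal spectrum, so \cite{CHH} applies.
\end{itemize}

Hence Theorem \ref{main2} follows from Theorem \ref{main1}, the ergodicity in case (ii) being a consequence of strong approximation \cite{Pr}. In the setting of Theorem \ref{main3} each $G_v$ is closed and non-compact, so it acts ergodically, and (b) gives \eqref{eq:main}. This implies mixing of all orders, because $H$ is proper and, by convolution, functions of finite complexity are $L^2$-dense among $1$-bounded functions.

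From now on we fix an action of $G_\Sigma$ with a uniform spectral gap.

\begin{lemma}\label{lem:pair}
Let $f,f'$ have complexity at most $R,R'$, and let $g\in G_\Sigma$.
\begin{itemize}
\item[(i)] The functions $gf$ and $ff'$ have complexity at most $RH(g)^2$ and $2RR'$, respectively.
\item[(ii)] If $\int f\dm=0$, then $|\langle gf,f\rangle|\ll R^cH(g)^{-\eta_0}$, where $\eta_0\in(0,1/2]$ depends only on $F$ and $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the definitions and from $|g_v^{-1}hg_v-1|_v\le\|g_v\|_v^2|h-1|_v$.

For (ii), let $P_v$ be the projection onto the $K_v(m_v)$-invariant vectors. By (S1) the operator $P_vg_vP_v$ has norm at most $cq_v^{cm_v}\|g_v\|_v^{-\eta}$ on $L_0^2$. Operators belonging to different places commute. So we may multiply these bounds over the finite places with $g_v\notin K_v$. Outside a fixed finite set of places we then have $c\le q_v^{\eta/2}\le\|g_v\|_v^{\eta/2}$. Therefore
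\[
|\langle gf,f\rangle|\ll R^c\prod_{v\text{ finite}}\|g_v\|_v^{-\eta/2}.
\]
If $v$ is Archimedean, translation at the other places preserves $\Lip_v$, and (S2) gives $|\langle gf,f\rangle|\ll R^c\|g_v\|_v^{-\eta}$. The geometric mean of these boundedly many estimates proves the claim.
\end{proof}

\noindent\textbf{Box norms.} For a function $f$ on a finite abelian group $V$ put $\Delta_hf(x):=f(x+h)\overline{f(x)}$. For a tuple $h=(h_1,\dots,h_s)$ put $\Delta_h:=\Delta_{h_1}\cdots\Delta_{h_s}$. The box seminorm along subgroups $V_1,\dots,V_s$, where $s\ge1$, is given by
\[
\|f\|_{V_1,\dots,V_s}^{2^s}:=\E_{x\in V}\E_{h\in V_1\times\dots\times V_s}\Delta_hf(x).
\]
We write $Z^{[s]}$ for the list of $s$ copies of $Z$, so that $\|f\|_{U^s(V)}:=\|f\|_{V^{[s]}}$ is the Gowers norm. Complex conjugation is denoted by $\cj$. We use the following standard consequences of the Cauchy--Schwarz inequality; see \cite{Go,TZ}.
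\begin{itemize}
\item[(B1)] The seminorm is symmetric in the subgroups. It does not decrease when a subgroup is made smaller or a further subgroup is appended.
\item[(B2)] If the functions $f_\sigma$, $\sigma\in\{0,1\}^s$, are $1$-bounded, then $|\E_{x,h}\prod_\sigma f_\sigma(x+\sigma\cdot h)|\le\|f_0\|_{V_1,\dots,V_s}$.
\item[(B3)] If $b_j$ is $1$-bounded and $V_j$-invariant for every $j$, then $|\E\,fb_1\cdots b_s|\le\|f\|_{V_1,\dots,V_s}$.
\end{itemize}

\section{Correlations over finite fields}

Let $\F$ be a field with $q$ elements, of any characteristic, and let $\chi$ be a non-trivial additive character. We identify $\PP^1(\F)$ with $\F\cup\{\infty\}$. Gowers norms of a function on $\PP^1(\F)$ refer to its restriction to $\F$. For distinct points $x_1,\dots,x_k\in\PP^1(\F)$ put
\[
\Lambda(f_1,\dots,f_k):=\E_{g\in\mathrm{PGL}_2(\F)}\prod_{i=1}^kf_i(gx_i).
\]

\begin{proposition}\label{prop:line}
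For $1$-bounded functions $f_1,\dots,f_k$ on $\PP^1(\F)$ we have
\[
\Lambda(f_1,\dots,f_k)=\prod_{i=1}^k\E f_i+O(q^{-\delta}),
\]
with constants depending only on $k$.
\end{proposition}

\begin{proof}
We use induction on $k$, the case $k=1$ being clear. Let $k\ge2$. We may assume that $q$ is large and, after moving the points, that all $x_i$ lie in $\F$.

Write $g$ as a uniform element $\gamma$ composed with a uniform affine map $z\mapsto az+b$. Allowing $a=0$ costs $O(1/q)$. The function $f_i(\gamma(ax_i+b))$ of $(a,b)\in\F^2$ is invariant under the line $\{ax_i+b=0\}$. So (B3) and (B1) give
\begin{equation}\label{eq:control}
|\Lambda(f_1,\dots,f_k)|\le\E_\gamma\|f_1\circ\gamma\|_{U^k(\F)}+O(1/q).
\end{equation}

Call a $1$-bounded function a \emph{$D$-phase} if it equals $\chi\circ Q$ outside a set of at most $D$ points of $\PP^1(\F)$, where $Q\in\F(z)$ and all poles of $Q$ are simple and belong to this set. Complex conjugation and composition with $\mathrm{PGL}_2(\F)$ preserve $D$-phases. The product of a $D$-phase and a $D'$-phase is a $(D+D')$-phase. If $Q$ is non-constant, the phase has mean $O_D(q^{-1/2})$ by Weil's bound \cite{We}. This holds in every characteristic because the poles are simple.

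We prove the following assertion by induction on $m$. The case $m=k$ is the proposition.
\begin{itemize}
\item[$(\mathrm A_m)$] For every $D\geq 1$, the claimed estimate holds with constants depending on $k$ and $D$, provided that at most $m$ of the $f_i$ are not $D$-phases.
\end{itemize}

\emph{The case $m=0$.} Let $Q_i$ be the rational function of $f_i$. The claim is clear if all $Q_i$ are constant. Otherwise we may assume that $Q_1$ has a pole $y$, so that $\E f_1\ll q^{-1/2}$. We have
\[
\Lambda(f_1,\dots,f_k)=\E_g\E_{t\in\F}\prod_if_i(g(x_i+t)).
\]
For all but a proportion $O(1/q)$ of the elements $g$, the point $g^{-1}y$ is finite and
\[
g^{-1}y-x_1\ne g^{-1}y'-x_j
\]
for every $j\ge2$ and every pole $y'$ of $Q_j$. For $y'=y$ this follows from $x_1\neq x_j$, and for $y'\ne y$ from double transitivity. For such $g$ the function $\sum_iQ_i(g(x_i+t))$ has a pole at $t=g^{-1}y-x_1$. The inner average is therefore $O(q^{-1/2})$, which proves $(\mathrm A_0)$.

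\emph{Passage to a dual function.} Assume $(\mathrm A_{m-1})$. After relabelling, at most $m-1$ of $f_2,\dots,f_k$ are not $D$-phases. We may also assume that
\begin{equation}\label{eq:smallmean}
\E f_2\ll q^{-1/2}.
\end{equation}
Indeed, if $f_2$ is a $D$-phase, then either \eqref{eq:smallmean} holds, or $f_2$ is constant outside $D$ points and the result for $k-1$ functions applies. If $f_2$ is not a $D$-phase, the result for $k-1$ functions lets us replace it by $(f_2-\E f_2)/2$.

Define
\[
\Phi(z):=\E_{g:\,gx_1=z}\prod_{i\ge2}f_i(gx_i),\qquad z\in\PP^1(\F).
\]
Then $\Lambda(f_1,\dots,f_k)=\E f_1\Phi$, and hence
\[
|\Lambda(f_1,\dots,f_k)|^2\le\E|\Phi|^2=\Lambda(\overline\Phi,f_2,\dots,f_k).
\]
Replacing all $f_i$ by $f_i\circ\gamma$ replaces $\Phi$ by $\Phi\circ\gamma$ and preserves our assumptions. By \eqref{eq:control} it thus suffices to show
\begin{equation}\label{eq:dual}
\|\Phi\|_{U^s(\F)}\ll_s q^{-\delta_s}\qquad\text{for every }s\ge2,
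\end{equation}
with some $\delta_s>0$. The functions $\chi(\xi z)$, extended by $1$ at infinity, are $1$-phases. By $(\mathrm A_{m-1})$ and \eqref{eq:smallmean}, all Fourier coefficients of $\Phi$ on $\F$ are $O(q^{-\delta})$. This proves \eqref{eq:dual} for $s=2$.

\emph{Lowering the degree.} Let $r\geq 1$, assume \eqref{eq:dual} for $s=r+1$, and put
\[
2\varepsilon:=\|\Phi\|_{U^{r+2}}^{2^{r+2}}=\E_{h\in\F^r}\|\Delta_h\Phi\|_{U^2}^4.
\]
Choosing a largest Fourier coefficient of each $\Delta_h\Phi$, we find a map $\varphi:\F^r\to\F$ and a set $\mathcal H\subseteq\F^r$ of density at least $\varepsilon$ such that
\begin{equation}\label{eq:large}
|\E_{z\in\F}\Delta_h\Phi(z)\chi(\varphi(h)z)|\ge\varepsilon\qquad(h\in\mathcal H).
\end{equation}
So there is a $1$-bounded function $w$ supported on $\mathcal H$ with
\[
\E_{z,h}\,w(h)\chi(\varphi(h)z)\Delta_h\Phi(z)\ge\varepsilon^2.
\]
Write $[h]:=h_1+\dots+h_r$. Among the factors of $\Delta_h\Phi(z)$, only $\Phi(z+[h])$ involves all coordinates of $h$. We expand this factor using
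\[
\Phi(z)=\E_{g:\,gx_1=0}\Phi_g(z),\qquad\Phi_g(z):=\prod_{i\ge2}f_i(z+gx_i)\qquad(z\in\F).
\]
For fixed $z$ and $g$ apply (B3) along the coordinate axes of $\F^r$, and then use H\"older's inequality. For $h^0,h^1\in\F^r$ and $\sigma\in\{0,1\}^r$ write $h^\sigma:=(h_1^{\sigma_1},\dots,h_r^{\sigma_r})$ and $\xi:=\sum_\sigma(-1)^{|\sigma|}\varphi(h^\sigma)$. We obtain
\[
\varepsilon^{2^{r+1}}\le\E_{h^0,h^1}\mathbf 1_{\mathcal H}(h^0)\Big|\E_{z,g}\,\chi(\xi z)\prod_\sigma\cj^{|\sigma|}\Phi_g(z+[h^\sigma])\Big|.
\]
Up to $O(1/q)$, the inner average equals $\Lambda(f_1',\dots,f_k')$, where
\[
f_1'(z):=\chi(\xi z),\qquad f_i'(z):=\prod_\sigma\cj^{|\sigma|}f_i(z+[h^\sigma])\quad(i\ge2).
\]
At most $m-1$ of these functions are not $2^rD$-phases. By $(\mathrm A_{m-1})$ the inner average is $O(q^{-\delta})$ whenever $\xi\ne0$.

If $\varepsilon^{2^{r+1}}\ll q^{-\delta}$ we are done. Otherwise we can fix $h^1$ such that a proportion at least $\varepsilon^{2^{r+1}}/2$ of the tuples $h=h^0$ lie in $\mathcal H$ and satisfy $\xi=0$. The equation $\xi=0$ has the form $\varphi(h)=\sum_{j=1}^r\varphi_j(h)$, where $\varphi_j$ does not depend on $h_j$. Now \eqref{eq:large} gives
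\[
\tfrac12\varepsilon^{2^{r+1}+2}\le\E_h\Big|\E_z\Delta_h\Phi(z)\prod_j\chi(\varphi_j(h)z)\Big|^2
\le\E_{z,z'}\|\Delta_{z-z'}\Phi\|_{U^r}\le\|\Phi\|_{U^{r+1}}^2.
\]
For the middle inequality we expanded the square and applied (B3) in $h$ once more. This proves \eqref{eq:dual} for $s=r+2$ and completes the inductions.
\end{proof}

\begin{corollary}\label{cor:line}
For $s\ge1$ and every $1$-bounded $f$ on $\PP^1(\F)$ we have
\[
\E_{g\in\mathrm{SL}_2(\F)}\|f\circ g\|_{U^s(\F)}^{2^s}=|\E f|^{2^s}+O(q^{-\delta}).
\]
\end{corollary}

\begin{proof}
Gowers norms are invariant under affine maps. So the term on the left depends only on $g\infty$, and we may average over $\mathrm{PGL}_2(\F)$ instead. The points $z+\sigma\cdot h$, $\sigma\in\{0,1\}^s$, are distinct for all but a proportion $O(1/q)$ of the $(z,h)\in\F^{s+1}$. Apply Proposition \ref{prop:line} to these points.
\end{proof}

The second estimate replaces box norms in random directions by a norm in a fixed direction. It is a variant of the concatenation theorems in \cite{TZ,Ku,KKL}, and we include a proof of the form we need.

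\begin{lemma}\label{lem:concat}
Let $N$ be a finite dimensional $\F$-vector space, $Z\subseteq N$ a subspace and $\kappa\in[0,1]$. Let $y_1,\dots,y_m$ be random vectors in $N$, not necessarily independent. Suppose that each $y_j$ lies in any given subspace not containing $Z$ with probability at most $\kappa$. Let $E_1,\dots,E_m$ be fixed subspaces and put $W_j:=E_j+\F y_j$. Then every $1$-bounded $f$ on $N$ satisfies
\begin{equation}\label{eq:concat}
\E\|f\|_{Z,W_1,\dots,W_m}\ll\big(\|f\|_{Z^{[s]}}+\kappa\big)^\delta,
\end{equation}
where $s$, $\delta$ and the implied constant depend only on $m$ and $\dim N$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be a fixed list of subspaces. If \eqref{eq:concat} holds for all $f$, we may apply it to $\Delta_hf$ and average over $h$ in the product of the members of $\mathcal A$. Jensen's inequality then gives
\begin{equation}\label{eq:concat2}
\E\|f\|_{\mathcal A,Z,W_1,\dots,W_m}\ll\big(\|f\|_{\mathcal A,Z^{[s]}}+\kappa\big)^\delta,
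\end{equation}
with constants that also depend on the length of $\mathcal A$. We prove \eqref{eq:concat} by induction on the weight $\sum_{j=1}^m(1+\operatorname{codim}E_j)$, using the induction hypothesis in the form \eqref{eq:concat2}.

The case $m=0$ is trivial. If $Z\subseteq E_m$, then (B1) allows us to replace $W_m$ by $Z$, and the hypothesis applies with $\mathcal A=(Z)$. So assume $Z\not\subseteq E_m$ and put $\mathcal B:=(Z,W_1,\dots,W_{m-1})$. Let primes refer to an independent copy of $(y_1,\dots,y_m)$. We claim that
\begin{equation}\label{eq:double}
\Big(\E\|f\|_{\mathcal B,W_m}^{2^{m+1}}\Big)^2\le\E'\E\,\|f\|_{\mathcal B',\mathcal B,W_m+W_m'}^2 .
\end{equation}
Indeed, $\|f\|_{\mathcal B,W_m}^{2^{m+1}}=\E_x\overline{f(x)}\Psi(x)$, where
\[
\Psi(x):=\E_{u\in W_m}\E_h\,f(x+u)\prod_{\sigma\ne0}\cj^{|\sigma|}\Delta_uf(x+\sigma\cdot h)
\]
and $h$ runs over the product of the members of $\mathcal B$. By Cauchy--Schwarz the left side of \eqref{eq:double} is at most $\E'\E\,\E_x\Psi(x)\overline{\Psi'(x)}$. For fixed $u,u'$ the average over $x,h,h'$ is bounded by $\|\Delta_{u-u'}f\|_{\mathcal B',\mathcal B}$, by (B2). Since $u-u'$ is uniform on $W_m+W_m'$, H\"older's inequality gives \eqref{eq:double}.

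With probability at least $1-\kappa$ we have $y_m'\notin E_m$. Fix such a value of the primed vectors. Then
\[
W_m+W_m'=(E_m+\F y_m')+\F y_m,
\]
so the weight has decreased. The hypothesis with $\mathcal A=\mathcal B'$ bounds the inner expectation in \eqref{eq:double} by $O((\|f\|_{\mathcal B',Z^{[s]}}+\kappa)^\delta)$. Now average over the primed vectors. By Jensen's inequality it remains to apply the hypothesis to $y_1',\dots,y_{m-1}'$ with $\mathcal A=Z^{[s]}$.
\end{proof}

\section{Mixing for bounded configurations in buildings}

In this section $v\in\Sigma$ is a good place with residue field $\F$ of order $q$. We refer to \cite{Ti,KP} for Bruhat--Tits theory. Let $\mathfrak B$ be the building of $G_v$, let $o$ be the vertex with stabilizer $K_v$, and put $S:=G_vo$. Since $\G$ is simply connected, every closed alcove contains exactly one point of $S$. For $x=go$ and a $K_v$-invariant function $f$ we write $xf:=gf$. We fix a representative of each of these countably many functions. An integral $\int\prod_ix_if_i\dm$ does not change when the same element of $G_v$ is applied to all $x_i$.

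Take a point of $S$ as the origin of an apartment. The walls are then given by $\alpha\in\Z$, where $\alpha$ runs over all relative roots, including the divisible ones. The roots take integer values at the points of $S$ in the apartment. For $p,p'\in\mathfrak B$ put
\[
d(p,p'):=\max_\alpha\alpha(p-p'),
\]
computed in any apartment containing both points. This function is $G_v$-invariant. We define the \emph{radius} of a finite non-empty set $Y\subseteq S$ by
\[
\rho(Y):=\inf_{p\in\mathfrak B}\max_{x\in Y}d(p,x).
\]
The goal of this section is the following estimate.

\begin{proposition}\label{prop:bounded}
Let $Y\subseteq S$ satisfy $|Y|\le k$ and $\rho(Y)\le r$. For $1$-bounded $K_v$-invariant functions $f_x$, $x\in Y$, we have
\[
\int\prod_{x\in Y}xf_x\dm=\prod_{x\in Y}\int f_x\dm+O(q^{-\delta}).
\]
The constants depend on $k$ and $r$, but not on $v$.
\end{proposition}

The proof is an induction on the radius, in the course of which the number of points grows. The first lemma ensures that it takes boundedly many steps.

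\begin{lemma}\label{lem:discrete}
There is an integer $N_0\geq 1$, depending only on $\G$, such that $\rho(Y)\in N_0^{-1}\Z$ for every $Y$. The infimum defining $\rho(Y)$ is attained.
\end{lemma}

\begin{proof}
Fix a closed alcove and an apartment containing it. Each $x\in Y$ can be moved into this apartment by an element fixing the alcove pointwise. Hence, on the alcove, $\max_xd(\cdot,x)$ is a maximum of finitely many functions $\alpha+j$ with $j\in\Z$.

Minimizing it is a linear program in $(p,r)$ with constraints of the form $\alpha(p)+j\le r$ and $\alpha(p)+j\ge0$. With the simple roots as coordinates, all data are integers, and the coefficients of the variables are bounded in terms of $\G$. The minimum is attained at a vertex, so by Cramer's rule its denominator is bounded. Thus the minima over all alcoves lie in a fixed set $N_0^{-1}\Z_{\ge0}$.
\end{proof}

For $p\in\mathfrak B$ and $t>0$ let $G_{p,t}\supseteq G_{p,t+}$ be the Moy--Prasad subgroups of $G_v$; see \cite{MP} and \cite[Chapter 13]{KP}. They decrease with $t$ and are normal in the stabilizer $G_p$. By the Moy--Prasad isomorphism, the quotient
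\[
V_{p,t}:=G_{p,t}/G_{p,t+}
\]
is a finite dimensional $\F$-vector space on which $G_p$ acts linearly.

\begin{lemma}\label{lem:mp}
Let $p\in\mathfrak B$, $t>0$ and $x\in S$.
\begin{itemize}
\item[(i)] If $d(p,x)\le t+1$, then $G_{p,t+}$ fixes $x$, and the stabilizer of $x$ in $V_{p,t}$ is a linear subspace.
\item[(ii)] The group $G_{p,t}$ fixes $x$ if and only if $d(p,x)<t+1$.
\item[(iii)] If $p'$ lies on the segment $[p,x]$ and is close enough to $p$, then $G_{p',t}\subseteq G_{p,t}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $\G$ is split over $F_v$, and work in an apartment containing $p$ and $x$. The group $G_{p,t}$ is generated by the affine root groups $U_\psi$ with $\psi(p)\ge t$, together with a subgroup of the torus that depends only on $t$ and fixes the apartment. The same holds for $G_{p,t+}$ with strict inequalities. The space $V_{p,t}$ is the direct sum of a toral part and of the lines $U_\psi/U_{\psi+1}$ with $\psi(p)=t$. Since the values $\psi(p)$ form a discrete set, (iii) follows.

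The group $U_\psi$ fixes $x$ exactly when the integer $\psi(x)$ is non-negative. Suppose that $d(p,x)\le t+1$. Then $\psi(p)>t$ forces $\psi(x)\ge0$, so $G_{p,t+}$ fixes $x$. The only summands of $V_{p,t}$ that move $x$ belong to affine roots with $\psi(p)=t$ and $\psi(x)=-1$. Such affine roots exist if and only if $d(p,x)=t+1$. Their gradients are positive on $p-x$ and hence lie in one positive system. A product of elements of these root groups therefore fixes $x$ only if each factor does. So the stabilizer is the sum of the other summands. This proves (i), and (ii) when $d(p,x)\le t+1$. If $d(p,x)=t'+1$ with $t'>t$, then already $G_{p,t'}$ moves $x$.

In general, pass to an unramified splitting field. The relative roots are the restrictions of the absolute ones, so $d$ is unchanged. The groups $G_{p,t}$, $G_{p,t+}$ and the space $V_{p,t}$ consist of the Frobenius fixed points of their split counterparts. The stabilizer of $x$ is a Frobenius stable subspace, and its fixed points form an $\F$-subspace of the same codimension. All three assertions follow.
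\end{proof}

We next treat the base of the induction.

\begin{lemma}\label{lem:base}
Let $x_1,\dots,x_k\in S$ be distinct points that form a set of radius at most $1$. If $f_1,\dots,f_k$ are $1$-bounded and $K_v$-invariant and $\int f_1\dm=0$, then
\[
I:=\int\prod_{i=1}^kx_if_i\dm\ll q^{-\delta}.
\]
\end{lemma}

\begin{proof}
We may assume that $k\ge2$ and $x_1=o$. Choose $p$ with $d(p,x_i)\le1$ for all $i$.

\emph{The flag variety.} No wall strictly separates $p$ from $x_i$, so these two points lie in a common closed alcove. As $G_p$ is transitive on the closed alcoves containing $p$, all $x_i$ lie in $G_po$. After applying an element of $K_v$, the point $p$ lies in the closed fundamental alcove at $o$. For the rest of this proof roots are absolute roots, and $\theta$ is the highest one. We have $\theta(p)=1$, since otherwise $G_p$ would fix $o$.

Let $L$ be the reductive quotient of the parahoric group $G_p$. It is a connected reductive $\F$-group, and its roots with respect to the standard maximal torus $T$ are the $\alpha$ with $\alpha(p)\in\{0,\pm1\}$. The action on $G_po$ factors through $L(\F)$, and $G_po=L(\F)/P(\F)$, where $P$ is the parabolic subgroup whose roots satisfy $\alpha(p)\le0$. It is a maximal parabolic subgroup over $\overline\F$, because $1-\theta$ is the only simple affine root that vanishes at $p$ but not at $o$.

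The opposite unipotent radical $N$ has the roots with $\alpha(p)=1$. It is a vector group, which we write additively. The root $\theta$ is fixed by Frobenius, so its root group is a line $Z\subseteq N$ defined over $\F$. Multiplying the barycentre of the facet of $p$ by a bounded integer $e\geq1$ gives an $\F$-cocharacter $\lambda$ of $T$ such that $\lambda(a)$ acts on $N$ by the scalar $a^e$. Let $\nu:No\to N$ be the coordinate map of the open cell of $L/P$, and let $\nu_\alpha$ be its root coordinates.

\emph{Generic directions.} Let $g$ be uniform in $L(\F)$. With probability $1-O(1/q)$ all points $gx_i$ lie in the open cell. On this event put $n_i:=\nu(gx_i)$, and put $n_i:=0$ otherwise. We claim that the vectors $y_j:=n_1-n_j$, $j\ge2$, satisfy the hypothesis of Lemma \ref{lem:concat} with $\kappa\ll1/q$.

A subspace not containing $Z$ lies in the kernel of a linear form $\ell$ with $\ell|_Z\ne0$. Consider the rational function
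\begin{equation}\label{eq:rational}
g\longmapsto\ell(\nu(gx_1))-\ell(\nu(gx_j))
\end{equation}
on $L$, and suppose that it vanishes identically over $\overline\F$. Replace $g$ by $tg$ with $t\in T$. By linear independence of the characters of $T$, we get $\nu_\theta(gx_1)=\nu_\theta(gx_j)$ identically in $g$.

Call two points $x,x'$ of $(L/P)(\overline\F)$ equivalent if $\nu_\theta(gx)=\nu_\theta(gx')$ as rational functions of $g$. This equivalence relation is $L$-invariant. It has more than one class, since distinct points of $Zo$ are inequivalent. As $P(\overline\F)$ is a maximal subgroup of $L(\overline\F)$, the classes are points. This contradicts $x_1\ne x_j$.

Thus \eqref{eq:rational} is non-zero. Its zero set belongs to an algebraic family, with parameters $x_1,x_j,\ell$, that is determined by one of finitely many root data with diagram automorphism. By the Lang--Weil upper bound \cite{LW} it has $O(q^{\dim L-1})$ rational points. Since $|L(\F)|\ge(q-1)^{\dim L}$, the claim follows.

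\emph{Reduction to a line.} From here on $N$ and $Z$ stand for their groups of rational points. For $\omega\in\Omega$ define $\phi_i^\omega(u):=((uo)f_i)(\omega)$ for $u\in N$. Applying $u\lambda(a)g$ to all points gives
\[
I=\int\E_g\,\E_{u\in N,\,b\in\F}\;w(b)\prod_{i=1}^k\phi_i^\omega(u+bn_i)\dm(\omega)+O(1/q).
\]
Here $w\le2e$ is the density of $a^e$, for uniform $a\in\F^\times$, with respect to the uniform measure on $\F$. On $N\times\F$ the weight $w$ is invariant under $Z\times\{0\}$, and the $j$-th factor is invariant under the line $\F(-n_j,1)$. By (B3) the average over $(u,b)$ has modulus at most $2e\|\phi_1^\omega\|_{Z,\F y_2,\dots,\F y_k}$. By Lemma \ref{lem:concat} and Jensen's inequality it therefore suffices to show, for each fixed $s$, that
\[
J:=\int\|\phi_1^\omega\|_{Z^{[s]}}^{2^s}\dm(\omega)\ll q^{-\delta}.
\]

By invariance of $\mu$, all cosets of $Z$ in $N$ contribute equally to $J$. Hence $J=\int\|\phi_1^\omega|_Z\|_{U^s(Z)}^{2^s}\dm$. The roots $\pm\theta$ define a homomorphism $\mathrm{SL}_2(\F)\to L(\F)$. The orbit $\Pi$ of $o$ under this group is a projective line, with affine part $Zo$. Using invariance again, we average $J$ over $\mathrm{SL}_2(\F)$ and apply Corollary \ref{cor:line} to the function $x\mapsto(xf_1)(\omega)$ on $\Pi$. This yields
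\[
J\le\int\big|\E_{x\in\Pi}\,xf_1\big|^2\dm+O(q^{-\delta})\le\frac1{q+1}+cq^{-\eta}+O(q^{-\delta}),
\]
where the off-diagonal terms were estimated by (S1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounded}]
We use induction on $r\in N_0^{-1}\Z$, for all $k$ simultaneously. Write each $f_x$ as its mean plus twice a $1$-bounded function of mean zero, and expand the product. Passing to a subset does not increase the radius. So it suffices to show that
\[
I:=\int\prod_{x\in Y}xf_x\dm\ll q^{-\delta}
\]
when $Y$ is non-empty and all $f_x$ have mean zero. For $r\le1$ this is Lemma \ref{lem:base}.

Now let $\rho(Y)=r>1$. Choose $p$ attaining the radius, and put $t:=r-1$ and $V:=V_{p,t}$. By Lemma \ref{lem:mp} the abelian group $V$ acts on $\{x\in S:d(p,x)\le r\}$, and its stabilizers $V_x$ are subspaces. Choose $x_1\in Y$ with $\dim V_{x_1}$ minimal, and put
\[
Y_1:=\{x\in Y:V_x=V_{x_1}\}.
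\]

We claim that $\rho(VY_1)<r$. If $x_1=p$, then $V_{x_1}=V$, and minimality would force $V$ to fix all of $Y$, contrary to Lemma \ref{lem:mp}(ii). So $x_1\neq p$, and we may move $p$ slightly towards $x_1$. This gives a point $p'$ with $d(p',x_1)<r$ and $G_{p',t}\subseteq G_{p,t}$. By Lemma \ref{lem:mp}(ii) the image of $G_{p',t}$ in $V$ lies in $V_{x_1}$. As $V$ is abelian, $V_{x_1}$ fixes every point of $VY_1$. The other implication of Lemma \ref{lem:mp}(ii) now gives $d(p',x)<r$ for all $x\in VY_1$, proving the claim.

In particular $Y_1\ne Y$. Let $y_1,\dots,y_s$ be the points of $Y\setminus Y_1$. By invariance,
\[
I=\int\E_{u\in V}\prod_{x\in Y}(ux)f_x\dm .
\]
As a function of $u$, the factor belonging to $y_j$ is $V_{y_j}$-invariant. Apply (B3) at each point of $\Omega$, then H\"older's inequality, and finally invariance to remove $u$. We get
\begin{equation}\label{eq:descent}
|I|^{2^s}\le\E_{h\in V_{y_1}\times\dots\times V_{y_s}}\int\prod_{\sigma\in\{0,1\}^s}\ \prod_{x\in Y_1}\big((\sigma\cdot h)x\big)\,\cj^{|\sigma|}f_x\dm .
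\end{equation}

By the choice of $x_1$, no $V_{y_j}$ is contained in $V_{x_1}$. Hence every $V_{y_j}$-orbit in $VY_1$ has at least $q$ points. For $\sigma\ne0$ and $x\in Y_1$ it follows that $(\sigma\cdot h)x=x_1$ has probability at most $1/q$. So, with probability $1-O(1/q)$, the point $x_1$ occurs exactly once in the product in \eqref{eq:descent}.

For such $h$, multiply together the functions attached to equal points. The result is a correlation over at most $2^kk$ distinct points of $VY_1$, and the function at $x_1$ still has mean zero. By Lemma \ref{lem:discrete} the radius is at most $r-N_0^{-1}$. The induction hypothesis shows that the integral is $O(q^{-\delta})$, and the proposition follows.
\end{proof}

\section{Horospherical averages and mixing of all orders}

We now prove Theorem \ref{main1} in the following form. It implies the original statement, because the left side of \eqref{eq:main} is at most $2$, while $RM^{-\delta}\ge1$ if $R\ge M^\delta$.

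\begin{theorem}\label{thm:restated}
For every $k$ there is $\delta_k>0$, independent of $\Sigma$, such that the following holds. If $f_1,\dots,f_k$ have complexity at most $M^{\delta_k}$ and $H(g_i^{-1}g_j)\ge M$ for $i\ne j$, then
\[
\int\prod_{i=1}^kg_if_i\dm=\prod_{i=1}^k\int f_i\dm+O(M^{-\delta_k}).
\]
\end{theorem}

We need a one-parameter subgroup that moves the given elements at very different speeds.

\begin{lemma}\label{lem:horo}
There are $b\ge1$ and constants $\kappa_v\ge1$, with $\kappa_v=1$ at good places, such that the following holds. Let $G_v$ be non-compact and $g_1,\dots,g_k\in G_v$. Then there are a continuous homomorphism $u:F_v\to G_v$ and numbers $s_1,\dots,s_k\in|F_v^\times|$ with
\[
\max_l s_l=1,\qquad\min_ls_l\le\kappa_v\Big(\max_{i,j}\|g_i^{-1}g_j\|_v\Big)^{-1/b},
\]
such that the conjugates $u_l(t):=g_l^{-1}u(t)g_l$ satisfy
\begin{gather*}
|u_l(t)-1|_v\le\kappa_vs_l|t|\quad\text{if }s_l|t|\le1,\\
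\kappa_v^{-1}\max\{1,s_l|t|\}\le\|u_l(t)\|_v\le\kappa_v\max\{1,s_l|t|\}^b\quad\text{for all }t .
\end{gather*}
\end{lemma}

\begin{proof}
Let $A$ be a maximal split torus and $U$ the unipotent radical of a minimal parabolic subgroup containing it. Let $\theta$ be the highest relative root. Its root group is a vector group that is central in $U$ \cite{BT}. A line in it gives an embedding $z:F_v\to U$ with $az(t)a^{-1}=z(\theta(a)t)$ for $a\in A$. At good places we make these choices over $\mathcal O_v$.

Write $z(t)=\sum_{j\ge0}t^jX_j$, so that $X_0=1$ and $X_1\ne0$. The matrix $X_j$ shifts the weights of $A$ by $j\theta$. Hence the degree of $z$ is bounded, and in a basis of weight vectors the $X_j$ occupy disjoint sets of entries. At a good place such a basis can be taken to span $\mathcal O_v^n$, the $X_j$ are integral, and $|X_1|_v=1$. Therefore $z$ satisfies the two displayed estimates with $s_l$ replaced by $1$.

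The Cartan and Iwasawa decompositions give
\[
G_v=\mathcal KA^+\mathcal K=\mathcal KAU
\]
for a compact symmetric set $\mathcal K$, which equals $K_v$ at good places. Choose $i,j$ with $\|g_i^{-1}g_j\|_v$ maximal, and write $g_i^{-1}g_j=waw'$ with $w,w'\in\mathcal K$ and $a\in A^+$. Put $u(t):=g_iwz(t)w^{-1}g_i^{-1}$. Writing $g_l^{-1}g_iw\in w_la_lU$ with $w_l\in\mathcal K$ and $a_l\in A$, we find
\[
u_l(t)=w_l\,z(\theta(a_l)t)\,w_l^{-1}.
\]
So the estimates hold with $s_l=|\theta(a_l)|$, after enlarging $\kappa_v$ at the places that are not good.

We may take $a_i=1$ and $a_j=a^{-1}$. The weights of $A$ are combinations of the simple roots with bounded coefficients. For suitable $b$ and $\kappa_v$ this gives
\[
s_i/s_j=|\theta(a)|\ge\kappa_v^{-1}\|g_i^{-1}g_j\|_v^{1/b}.
\]
Finally rescale $t$ so that $\max_ls_l=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:restated}]
We use induction on $k$, for all sets $\Sigma$ simultaneously. The case $k=1$ is trivial. Let $k\ge2$, and assume the theorem for fewer than $k$ functions with a common exponent $\delta_{k-1}\le1$. Throughout we may assume that $M$ exceeds any given constant. Let $a$ be the number of Archimedean places of $F$, and put
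\[
\beta:=\frac1{2bk^2},\qquad
\varepsilon:=\min\Big\{\frac{\beta}{a+3},\frac{\delta_{k-1}}{8b+3}\Big\},\qquad
\delta':=\frac{\varepsilon\eta_0}{8c}.
\]
It is convenient to set $q_v:=2$ at Archimedean places.

\medskip
\emph{Step 1: small places.} Suppose that $\|g_1^{-1}g_2\|_v=1$ for all $v$ with $q_v>M^\varepsilon$. We show that in this case the theorem holds with exponent $\delta'$. Put $R:=M^{\delta'}$.

Apply Lemma \ref{lem:horo} at every $v\in\Sigma$ with $G_v$ non-compact and $q_v\le M^\varepsilon$, and let $r_v^{-1}$ be the least of the numbers $s_l$ at $v$. Then $\prod_vr_v\gg M^{1/b}$. Sort the places with $r_v>1$ according to a pair of indices at which $s_l$ is least and largest. After relabelling, we obtain a set $\Theta$ of places with $\prod_{v\in\Theta}r_v\ge M^\beta$, such that $s_1=r_v^{-1}$ and $s_2=1$ at every $v\in\Theta$.

Let $f_1$ be invariant under $\prod_vK_v(m_v)$, where $\prod_vq_v^{m_v}\le R$. Put $w_v:=q_v^{m_v}$ at finite places and $w_v:=M^\varepsilon$ at Archimedean places. For $v\in\Theta$ let $\bar n_v$ be the largest integer with
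\[
q_v^{\bar n_v}\le r_v/(\kappa_vw_v).
\]
Equality holds at good places. Hence
\[
\prod_{v\in\Theta}q_v^{\max\{\bar n_v,0\}}\gg M^{\beta-(a+1)\varepsilon}\ge M^{2\varepsilon}.
\]
Lowering one exponent by $1$ divides this product by at most $M^\varepsilon$. We can therefore choose $\Theta'\subseteq\Theta$ and integers $1\le n_v\le\bar n_v$ for $v\in\Theta'$ such that
\[
M^\varepsilon\le Q:=\prod_{v\in\Theta'}q_v^{n_v}\le M^{2\varepsilon}.
\]

Let $t=(t_v)_{v\in\Theta'}$ have independent coordinates, uniform in the balls $|t_v|\le q_v^{n_v}$. Let $u(t)\in G_\Sigma$ be the product of the local elements given by Lemma \ref{lem:horo}, and put $u_l(t):=g_l^{-1}u(t)g_l$. By construction $|u_1(t)-1|_v\le w_v^{-1}$ for $v\in\Theta'$. Thus
\[
\|u_1(t)f_1-f_1\|_\infty\ll RM^{-\varepsilon},\qquad H(u_l(t))\ll Q^b\quad(1\le l\le k).
\]

By the induction hypothesis we may replace $f_2$ by $(f_2-\int f_2\dm)/2$. So assume that $f_2$ has mean zero. Invariance of $\mu$ under $u(t)$ gives
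\[
I:=\int\prod_{l=1}^kg_lf_l\dm=\int g_1f_1\cdot\E_t\prod_{l\ge2}g_lu_l(t)f_l\dm+O(RM^{-\varepsilon}).
\]
Let $t'$ be an independent copy of $t$. By Cauchy--Schwarz,
\[
|I|^2\ll\E_{t,t'}\int\prod_{l\ge2}g_l\Big(u_l(t)f_l\cdot\overline{u_l(t')f_l}\Big)\dm+R^2M^{-2\varepsilon}.
\]
By Lemma \ref{lem:pair}(i) the $k-1$ functions in brackets have complexity $O(R^2Q^{4b})=O(M^{(8b+2)\varepsilon})$. This is at most $M^{\delta_{k-1}}$ for large $M$. So the induction hypothesis applies. Keeping only the factor with $l=2$ in its main term, we get
\[
|I|^2\ll\E_{t,t'}|\langle u_2(t-t')f_2,f_2\rangle|+M^{-\delta_{k-1}}+R^2M^{-2\varepsilon}.
\]

By Lemma \ref{lem:pair}(ii) and the lower bound in Lemma \ref{lem:horo}, the first term is
\[
\ll R^c\prod_{v\in\Theta'}\E|t_v-t_v'|^{-\eta_0}.
\]
Since $\eta_0\le1/2$, each factor is at most $C_0q_v^{-n_v\eta_0}$ with an absolute constant $C_0$. Outside a fixed finite set of places $C_0\le q_v^{\eta_0/2}$, so the product is $O(Q^{-\eta_0/2})$. Altogether
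\[
|I|^2\ll M^{c\delta'-\varepsilon\eta_0/2}+M^{-\delta_{k-1}}+M^{2\delta'-2\varepsilon}\ll M^{-2\delta'},
\]
as required.

\medskip
\emph{Step 2: a single place.} Let $v\in\Sigma$ be good and $q:=q_v$. Let $h_1,\dots,h_m\in G_v$, where $m\le k$, represent distinct cosets $h_iK_v$. We claim that there is $\delta''>0$, independent of $v$, such that
\begin{equation}\label{eq:local}
\int\prod_{i=1}^mh_i\phi_i\dm=\prod_{i=1}^m\int\phi_i\dm+O(q^{-\delta''})
\end{equation}
for all $1$-bounded $K_v$-invariant functions $\phi_i$. In this step we consider only the action of $G_v$, and complexity refers to the set of places $\{v\}$.

Fix an integer $B\ge2/\delta'$, and put $d_{ij}:=\log_q\|h_i^{-1}h_j\|_v$. For some $D\in\{1,B,\dots,B^{k^2}\}$ the interval $(D,BD]$ contains none of the $d_{ij}$. By the triangle inequality, $d_{ij}\le D$ is then an equivalence relation on the indices. For each class $J$ choose a member $i(J)$ and put
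\[
\Phi_J:=\prod_{j\in J}h_{i(J)}^{-1}h_j\phi_j .
\]
This function is $K_v(2D)$-invariant.

Put $M':=q^{BD}$. The elements $h_{i(J)}$ have mutual heights at least $M'$, the functions $\Phi_J$ have complexity at most $q^{2D}\le(M')^{\delta'}$, and $q\le(M')^\varepsilon$. We apply Step 1 if there are $k$ classes, and the induction hypothesis if there are fewer. In both cases
\[
\int\prod_ih_i\phi_i\dm=\int\prod_Jh_{i(J)}\Phi_J\dm=\prod_J\int\Phi_J\dm+O(q^{-2}).
\]

Every root is a difference of two weights of the representation on $F_v^n$. The Cartan decomposition therefore gives $d(o,ho)\le2\log_q\|h\|_v$ for $h\in G_v$. So the points $h_jo$, $j\in J$, form a set of radius at most $2B^{k^2}$. Applying Proposition \ref{prop:bounded} to each integral $\int\Phi_J\dm$ proves \eqref{eq:local}.

\medskip
\emph{Step 3: the general case.} Put $\delta_k:=\min\{\delta',\varepsilon\delta''\}$, and let $f_i$, $g_i$ and $M$ be as in the theorem. By Step 1 we may assume that there is a place $v$ with $q_v>M^\varepsilon$ and $\|g_1^{-1}g_2\|_v>1$. Since $M$ is large, $v$ is good. Since the complexity of the $f_i$ is less than $q_v$, they are all $K_v$-invariant.

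Partition the indices according to the cosets $(g_i)_vK_v$. There are at least two classes. For a class $J$ with coset $h_JK_v$ we have
\[
\prod_{i\in J}g_if_i=h_J\phi_J,
\]
where $\phi_J$ is $1$-bounded and $K_v$-invariant, because the components at the other places commute with $G_v$. Thus \eqref{eq:local} gives
\[
\int\prod_{i=1}^kg_if_i\dm=\prod_J\int\prod_{i\in J}g_if_i\dm+O(M^{-\varepsilon\delta''}).
\]
Each class has fewer than $k$ members. By the induction hypothesis for $G_\Sigma$, the factor belonging to $J$ equals $\prod_{i\in J}\int f_i\dm+O(M^{-\delta_{k-1}})$. This completes the induction, and with it the proof of Theorem \ref{main1}.
\end{proof}

\end{document}
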